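\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Pn}{\mathbb{P}_n}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\hel}{d_{\mathrm{H}}}
\newcommand{\fn}{\hat f_n}

\begin{document}

\title{The total variation risk of the log-concave\\ maximum likelihood estimator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The log-concave maximum likelihood estimator of a density on $\R^d$ is minimax optimal in Hellinger distance, up to a logarithmic factor, in every dimension. We determine its worst-case risk in total variation distance. This risk is of exact order $n^{-2/(d+4)}$ when $d\le 3$, which is the minimax rate. It is of exact order $n^{-1/d}$ when $d\ge5$, which is polynomially slower than the minimax rate. When $d=4$, it is within a factor $O(\log^{1/2}n)$ of the minimax lower bound $n^{-1/4}$. The upper bounds hold over all log-concave densities. They rest on a one-sided, multivariate form of Marshall's inequality, which we apply to a sequence of majorants of the true density and combine with local entropy bounds. The same inequality yields the lower bound. It also shows that for each $d\ge5$ there is a single density at which the risk is of order $n^{-1/d}$ up to logarithmic factors.
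\end{abstract}

\section{Introduction}

A shape constraint often allows a density to be estimated by maximum likelihood with no smoothing parameter. The idea goes back to \citet{Grenander1956} for decreasing densities, and its main multivariate instance is log-concavity \citep{CSS2010,DSS2011}; see \citet{Samworth2025} for a survey. An estimator without tuning parameters cannot be adjusted to suit the loss function, so it is natural to ask whether its optimality for one loss carries over to another.

We study this question for the total variation distance, which is the largest error made in estimating the probability of an event. Let $\F_d$ denote the set of upper semi-continuous, log-concave densities on $\R^d$. Let $X_1,\ldots,X_n$ be independent with density $f_0\in\F_d$, where $n\ge d+1$, and let $\fn$ maximise the likelihood over $\F_d$. Write
\[
\tv(f,g):=\frac12\int|f-g|\qquad\text{and}\qquad \hel^2(f,g):=\int(f^{1/2}-g^{1/2})^2,
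\]
so that $\tv\le\hel$. The Hellinger risk of $\fn$ is well understood. By results of \citet{KS2016} and \citet{KDR2019},
\begin{equation}\label{Eq:Hel}
\sup_{f_0\in\F_d}\E_{f_0}\hel^2(\fn,f_0)\le C_d\times
\begin{cases} n^{-4/5}&\text{if } d=1,\\ n^{-2/(d+1)}\log n&\text{if } d\ge2,\end{cases}
\end{equation}
and no estimator improves on these powers of $n$. See also \citet{DW2016}, \citet{CDSS2018} and \citet{Han2021}.

In total variation, the minimax rate is different. \citet{DKS2017} constructed an estimator with rate $n^{-2/(d+5)}$, and \citet{KDR2019} showed that the minimax rate is $n^{-2/(d+4)}$, both up to logarithmic factors. Neither upper bound concerns $\fn$. For the maximum likelihood estimator with $d\ge2$, the best general bound of which we are aware is the square root of~\eqref{Eq:Hel}, of order $n^{-1/(d+1)}\log^{1/2}n$. This leaves a polynomial gap for every $d\ge3$, and in these dimensions it does not decide whether $\fn$ is rate optimal.

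Our results close the gap in the exponent. Together they give
\begin{equation}\label{Eq:Main}
\sup_{f_0\in\F_d}\E_{f_0}\tv(\fn,f_0)\asymp
\begin{cases} n^{-2/(d+4)}&\text{if } d\le3,\\ n^{-1/d}&\text{if } d\ge5.\end{cases}
\end{equation}
When $d=4$, the risk lies between constant multiples of $n^{-1/4}$ and $n^{-1/4}\log^{1/2}n$; we do not determine the power of the logarithm. Thus $\fn$ attains the minimax exponent if and only if $d\le4$. For $d\ge5$, it needs of order $\epsilon^{-d}$ observations to guarantee total variation risk $\epsilon$, whereas about $\epsilon^{-(d+4)/2}$ suffice for the best estimator.

The starting point is an idea of \citet{KGS2018}. For univariate densities that are close to log-affine on their support, they bounded the total variation error directly, without passing through the Hellinger distance. Their tool was a deterministic inequality in the style of \citet{Marshall1970}, which converts the optimality conditions for $\fn$ into a bound in terms of the empirical process. In Section~\ref{Sec:Upper}, we give an inequality of this kind for every dimension and every true density. We combine it with a second idea from the same paper: under a shape constraint, closeness in an integral sense forces pointwise bounds, and these reduce the local entropy. In Section~\ref{Sec:Lower}, we apply the same inequality with a data-dependent comparison function to obtain the lower bound.

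There are several related lines of work. \citet{FGKS2021} proved adaptation results for $d\in\{2,3\}$. When $d=3$, these imply the rate $n^{-2/7}$, up to logarithmic factors, on subclasses such as the densities bounded away from zero on a polytope. \citet{SW2010} conjectured a change of behaviour at $d=4$, with the exponents in~\eqref{Eq:Main}, for the error at a fixed point; our theorems concern a different loss and do not address that conjecture. \citet{BM1993} showed that minimum contrast estimators over large classes can be suboptimal. \citet{KGGS2024} proved this for least squares estimators in convex regression with $d\ge5$, and we compare their result with ours in Section~\ref{Sec:Lower}.

Sections~\ref{Sec:ProofsUpper} and~\ref{Sec:ProofsLower} contain the proofs, and supporting lemmas are collected in the Appendix. We write $P_0$ for the distribution with density $f_0$, $\Pn$ for the empirical distribution, and $Qg:=\int g\,dQ$. The Euclidean norm is $\|\cdot\|$, and $\D:=\{1,2,4,\ldots\}$. We put $x_+:=\max(x,0)$, $x\wedge y:=\min(x,y)$ and $\log_+x:=\log\max(x,1)$. The letters $c,C$ denote positive constants that depend only on $d$ and may change between occurrences. We write $x\lesssim y$ if $x\le Cy$, and $x\asymp y$ if $x\lesssim y\lesssim x$.

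\section{Rates for arbitrary log-concave densities}\label{Sec:Upper}

Define
\[
r_{n,d}:=\begin{cases} n^{-2/(d+4)}&\text{if } d\le3,\\ n^{-1/4}\log^{1/2}n&\text{if } d=4,\\ n^{-1/d}&\text{if } d\ge5.\end{cases}
\]
\begin{theorem}\label{Thm:Upper}
For every $d\ge1$, there exists $C_d>0$ such that for all $n\ge d+1$,
\[
\sup_{f_0\in\F_d}\E_{f_0}\tv(\fn,f_0)\le C_d\,r_{n,d}.
\]
\end{theorem}
No condition is placed on the support or smoothness of $f_0$. Every estimator has worst-case risk at least $cn^{-2/(d+4)}$; this known fact is recorded as Lemma~\ref{Lem:Minimax}. Hence Theorem~\ref{Thm:Upper} is sharp for $d\le3$. The case $d=1$ already follows from~\eqref{Eq:Hel}. For $d=2$ the theorem removes a logarithmic factor, and for $d\ge3$ it improves the power of $n$.

The slow rate in~\eqref{Eq:Hel} is caused by thin layers in which $f_0$ falls steeply to zero. A relative error of order one on a layer of probability $p$ contributes about $p^{1/2}$ to the Hellinger distance, but only about $p$ to the total variation distance. The difficulty is to show that errors in such a layer do not spread to the rest of the fit through the concavity constraint. The following inequality allows us to do this.

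\begin{lemma}\label{Lem:Marshall}
Let $X_1,\ldots,X_n\in\R^d$ have a $d$-dimensional convex hull, and let $f_0$ be any density. Let $g:\R^d\to(0,\infty)$ be log-concave, and put $\Delta:=\log_+(\fn/g)$. Then
\begin{equation}\label{Eq:M1}
\int\Delta\,(\fn-f_0)\le(\Pn-P_0)\Delta.
\end{equation}
If moreover $g\ge f_0$, then
\begin{equation}\label{Eq:M2}
\int(\Delta\wedge1)^2\fn\le2(\Pn-P_0)\Delta.
\end{equation}
\end{lemma}
\noindent\textbf{Remark}: The lemma is deterministic, so $g$ may depend on the data. It need not be integrable. The proof consists of a particular choice of perturbation in the variational inequality of \citet{DR2009} and \citet{DSS2011}.

Lemma~\ref{Lem:Marshall} controls only the overshoot of $\fn$. This suffices for our purpose, because $\tv(\fn,f_0)=\int(\fn-f_0)_+$. The link with Marshall's inequality is clearest when $g$ is constant.
\begin{corollary}\label{Cor:Uniform}
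In the setting of Lemma~\ref{Lem:Marshall}, if $f_0$ is the uniform density on a convex body containing the data, then
\[
\tv(\fn,f_0)\le(d+1)\sup\bigl\{(\Pn-P_0)(K):K\subseteq\R^d\text{ convex}\bigr\}.
\]
\end{corollary}
When $d=1$, the right-hand side is at most four times the Kolmogorov distance between $\Pn$ and $P_0$. This is the bound obtained for uniform densities by \citet{KGS2018}.

For general $f_0$, we take $g$ to be a majorant of $f_0$ whose steep parts have been flattened. Let $\Psi$ be the set of lower semi-continuous convex functions $\psi:\R^d\to[0,\infty]$ such that
\begin{equation}\label{Eq:Psi}
\psi(x)\ge\|x\|\ \text{ for all } x,\qquad \psi(x)\le b\ \text{ for } \|x\|\le1/b.
\end{equation}
Lemma~\ref{Lem:Normal} provides $A,b\ge1$, depending only on $d$, such that after an affine transformation we have $f_0=Ae^{-\psi_0}$ with $\psi_0\in\Psi$, and such that the event
\[
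\Omega:=\{\fn=Ae^{-\hat\psi}\text{ for some }\hat\psi\in\Psi\}
\]
has probability at least $1-C/n$. For $\psi\in\Psi$ and $\nu\ge1$, define
\begin{equation}\label{Eq:T}
T_\nu\psi(x):=\inf_{0<t\le1}\frac{\psi(tx)+\nu}{t}-\nu.
\end{equation}
On each ray from the origin, $T_\nu\psi$ follows $\psi$ until it meets a supporting line through $(0,-\nu)$, and then follows that line. It is a convex minorant of $\psi$ with Lipschitz constant $O(\nu)$. The construction is a radial variant of the Lipschitz approximation used by \citet{DSS2011} and \citet{BS2021}, and has the advantage that it can be analysed one ray at a time.

\begin{proposition}\label{Prop:Over}
Let $f_0=Ae^{-\psi_0}$ with $\psi_0\in\Psi$. For $\lambda\in\D$, let $g_\lambda:=Ae^{-T_\lambda\psi_0}$ and
\[
\hat\En_\lambda:=\int\bigl\{\log_+(\fn/g_\lambda)\wedge1\bigr\}^2\fn.
\]
Then $\E_{f_0}(\hat\En_\lambda^{1/2}\one_\Omega)\lesssim\lambda^{3/7}r_{n,d}$.
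\end{proposition}
The set on which $g_\lambda\ne f_0$ has $g_\lambda$-mass $O(1/\lambda)$. As a result, the scale $\lambda$ enters the total variation distance with weight $\lambda^{-1/2}$, and Theorem~\ref{Thm:Upper} follows because $3/7<1/2$.

The main obstacle in proving Proposition~\ref{Prop:Over} is that $\fn$ may itself fall steeply. However, if $\log(\fn/g_\lambda)$ has height $a\le1$ where the fall begins, then it is at least $a/2$ on the preceding part of the ray, over a relative length of order $a/\lambda$. So $\hat\En_\lambda$ controls the average of $a^3/\lambda$ over rays. This makes the steep part of the overshoot thin enough to be handled by chaining.

\section{Rates for densities that are close to Gaussian}\label{Sec:Lower}

We now show that Theorem~\ref{Thm:Upper} cannot be improved when $d\ge5$.
\begin{theorem}\label{Thm:Lower}
Let $d\ge5$. There exists $c_d>0$ such that:
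\begin{enumerate}
\item[(i)] $\sup_{f_0\in\F_d}\E_{f_0}\tv(\fn,f_0)\ge c_d\,n^{-1/d}$ for all $n\ge d+1$;
\item[(ii)] there is a density $f_0\in\F_d$, not depending on $n$, for which
\[
\Pr\bigl\{\tv(\fn,f_0)\ge c_d\,n^{-1/d}\log^{-2d}n\bigr\}\to1\qquad\text{as } n\to\infty.
\]
\end{enumerate}
\end{theorem}
The densities used in the proof are within constant factors of the standard Gaussian density on all of $\R^d$, so the slow rate is not a boundary effect.

The closest earlier result is that of \citet{KGGS2024}. They proved that several least squares estimators of a convex regression function have worst-case squared $L_2$ risk $n^{-2/d}$, up to logarithmic factors, when $d\ge5$. We take from them the choice of a piecewise affine approximation to a quadratic with about $n^{1/2}$ pieces. Theorem~\ref{Thm:Lower} differs from their result in the following ways.
\begin{enumerate}
\item Their estimators have a polytopal domain or a Lipschitz constraint, and are suboptimal for the loss that defines them. The estimator $\fn$ is unrestricted, and has the optimal exponent in Hellinger distance.
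\item Our lower bound is for an $L_1$ distance, and would not follow from a lower bound for an $L_2$ or Hellinger distance.
\item Part~(i) matches the upper bound with no logarithmic loss.
\item Their least favourable function varies with $n$, whereas part~(ii) concerns one density at all large sample sizes.
\end{enumerate}

Both parts follow from a local statement. Put $j_n:=\lceil(\log_2n)/(2d)\rceil$ and $\delta_n:=2^{-j_n}$, so that $\delta_n\asymp n^{-1/(2d)}$.
\begin{proposition}\label{Prop:Local}
Let $d\ge5$. For all large $n$, let $t_n\in[0,4]$ and $\ell_n\in[\log^{-3}n,1]$ be integer multiples of $\delta_n$. Let $u_n:\R\to\R$ be convex, with $t^2/2\le u_n(t)\le t^2/2+1$ for all $t$. Suppose that on $[t_n-4\ell_n,t_n+4\ell_n]$, the function $u_n$ is the piecewise linear interpolant of $t^2/2$ at the points of $\delta_n\mathbb Z$. Let the $n$ observations have density $f_0(x)\propto\exp\{-\sum_{i=1}^du_n(x_i)\}$. Then, for some $\gamma>0$ depending only on $d$,
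\[
\Pr\bigl\{\tv(\fn,f_0)>\gamma\ell_n^d\delta_n^2\bigr\}\to1.
\]
\end{proposition}
The idea is as follows. A quadratic remains convex if we raise it by about $n^{-2/d}$ in the gaps between the observations. A convex function that is close to a piecewise affine one has much less freedom to follow the data. Since $-\log f_0$ is locally within $O(\delta_n^2)$ of a quadratic, inequality~\eqref{Eq:M1} forces $\fn$ away from $f_0$ when $\delta_n^4\asymp n^{-2/d}$. Placing bumps in empty cells is a classical device; compare \citet{BM1993}.

\section{Proofs from Section~\ref{Sec:Upper}}\label{Sec:ProofsUpper}

\begin{proof}[Proof of Theorem~\ref{Thm:Upper}]
The estimator is affine equivariant \citep[Remark~2.4]{DSS2011} and $\tv$ is affine invariant, so we may use the normalisation of Lemma~\ref{Lem:Normal}. Let $U_\lambda:=\{g_\lambda>f_0\}$. By Lemma~\ref{Lem:T}, we have $g_1\ge g_2\ge g_4\ge\cdots\ge f_0$ and $\int_{U_\lambda}g_\lambda\lesssim1/\lambda$. In particular $\int(g_\lambda-f_0)\to0$, and so
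\begin{equation}\label{Eq:Tele}
\tv(\fn,f_0)=\int(\fn-g_1)_++\sum_{\lambda\in\D}\int\bigl(\fn\wedge g_\lambda-\fn\wedge g_{2\lambda}\bigr).
\end{equation}
Since $1-e^{-x}\le x\wedge1$, the first term is at most $\hat\En_1^{1/2}$ by the Cauchy--Schwarz inequality. The integrand with index $\lambda$ vanishes except at points of $U_\lambda$ where $\fn>g_{2\lambda}$. At such a point it equals
\[
(\fn\wedge g_\lambda)\Bigl(1-\frac{g_{2\lambda}}{\fn\wedge g_\lambda}\Bigr)
\le(\fn g_\lambda)^{1/2}\Bigl(1-\frac{g_{2\lambda}}{\fn}\Bigr)
\le(\fn g_\lambda)^{1/2}\bigl\{\log_+(\fn/g_{2\lambda})\wedge1\bigr\}.
\]
Its integral is therefore at most $C(\hat\En_{2\lambda}/\lambda)^{1/2}$. It follows from~\eqref{Eq:Tele} and Proposition~\ref{Prop:Over} that
\[
\E_{f_0}\tv(\fn,f_0)\lesssim\Pr(\Omega^c)+\sum_{\lambda\in\D}\lambda^{-1/2}\,\E_{f_0}(\hat\En_\lambda^{1/2}\one_\Omega)
\lesssim\frac1n+r_{n,d}\sum_{\lambda\in\D}\lambda^{-1/14}\lesssim r_{n,d}.\qedhere
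\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lem:Marshall}]
The function $\hat\phi:=\log\fn$ maximises $\Pn\phi-\int e^\phi$ over all upper semi-continuous concave $\phi$ that tend to $-\infty$ at infinity \citep[Theorem~2.2]{DSS2011}. The function $\Delta$ is bounded, and vanishes outside the convex hull of the data. For $t\in[0,1]$,
\[
\hat\phi-t\Delta=(1-t)\hat\phi+t\min(\hat\phi,\log g)
\]
is an admissible $\phi$. The right derivative of the objective at $t=0$ is thus non-positive, which means that $\int\Delta\fn\le\Pn\Delta$. Subtracting $P_0\Delta$ gives~\eqref{Eq:M1}. If $g\ge f_0$, then on $\{\Delta>0\}$ we have $\fn-f_0\ge(1-e^{-\Delta})\fn\ge(\Delta\wedge1)\fn/2$. This gives~\eqref{Eq:M2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Uniform}]
Take $g$ to be the constant $\sup f_0$. We may assume that the convex set $S:=\{\Delta>0\}$ has positive volume. Let $a:=\sup\Delta$. Since $\Delta$ is concave and positive on $S$, its average over $S$ is at least $a/(d+1)$. On $S$, the function $\fn-f_0=g(e^\Delta-1)$ is an increasing function of $\Delta$. Chebyshev's association inequality and~\eqref{Eq:M1} therefore give
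\[
\frac{a}{d+1}\,\tv(\fn,f_0)\le\int\Delta(\fn-f_0)\le\int_0^a(\Pn-P_0)(\{\Delta>t\})\,dt.
\]
Each set $\{\Delta>t\}$ is convex, and the result follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Over}]
Fix $\lambda\in\D$ and let $h:=T_\lambda\psi_0$. For $\psi\in\Psi$ and $\nu\in\D$, write
\begin{equation}\label{Eq:Notation}
\begin{gathered}
\Delta:=(h-\psi)_+,\qquad\Delta_\nu:=(h-T_\nu\psi)_+,\qquad S_\nu:=\{T_\nu\psi<\psi\wedge h\},\\
\En(\psi):=A\int(\Delta\wedge1)^2e^{-\psi}.
\end{gathered}
\end{equation}
Then $\Delta_\nu\ge\Delta_{2\nu}\ge\Delta$, with equality throughout outside $S_\nu$. Define
\[
\epsilon_*:=\begin{cases}\lambda^{d/(d+4)}r_{n,d}&\text{if } d\le3,\\ \lambda^{1/4}r_{n,d}&\text{if } d\ge4,\end{cases}
\]
so that $\epsilon_*\le\lambda^{3/7}r_{n,d}$. Since $\hat\En_\lambda\le1$, we may assume that $\epsilon_*\le1$. Let $\Psi(\epsilon):=\{\psi\in\Psi:\En(\psi)\le\epsilon^2\}$. We claim that for each $\epsilon\in[\epsilon_*,1]$, there is a random variable $Z_\epsilon\ge0$ with
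\begin{equation}\label{Eq:Claim}
\sup_{\psi\in\Psi(\epsilon)}(\Pn-P_0)\Delta\le\frac{\epsilon^2}{16}+Z_\epsilon
\qquad\text{and}\qquad
\E Z_\epsilon\lesssim\epsilon^2(\epsilon_*/\epsilon)^{5/4}.
\end{equation}

Assume this for now. On $\Omega$ we have $\hat\En_\lambda=\En(\hat\psi)$. If also $\epsilon^2/4<\hat\En_\lambda\le\epsilon^2$, then~\eqref{Eq:M2} with $g=g_\lambda$ and~\eqref{Eq:Claim} imply that $Z_\epsilon>\epsilon^2/16$. By Markov's inequality, this has probability at most $C(\epsilon_*/\epsilon)^{5/4}$. Summing over $\epsilon=2^{-k}\in[\epsilon_*,1]$, we obtain
\[
\E(\hat\En_\lambda^{1/2}\one_\Omega)\le\epsilon_*+C\sum_\epsilon\epsilon\,(\epsilon_*/\epsilon)^{5/4}\lesssim\epsilon_*,
\]
as required.

It remains to prove~\eqref{Eq:Claim}. Let $w(x):=(1+\|x\|)^2$ and $\|g\|_w:=\sup_x|g(x)|/w(x)$. Put
\[
W_\nu:=\Delta_\nu-\Delta_{2\nu}=h\wedge T_{2\nu}\psi-h\wedge T_\nu\psi.
\]
This function is continuous and non-negative, and vanishes outside $S_\nu$. The maps $g\mapsto h\wedge g$ and $g\mapsto(h-g)_+$ do not increase $\|\cdot\|_w$-distances. Hence, by Lemmas~\ref{Lem:T}(i) and~\ref{Lem:Entropy}, the class $\{W_\nu:\psi\in\Psi(\epsilon)\}$ satisfies the size and entropy conditions of Lemma~\ref{Lem:Chain} with $K=C\nu$.

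\medskip
\emph{The steep part}: Let $\kappa:=(\lambda\epsilon^2)^{1/3}\wedge1$. Choose $\mu\in\D$ with $C_1\lambda/\kappa\le\mu<2C_1\lambda/\kappa$, where $C_1\ge2$. If $C_1$ is large enough, depending only on $d$, then Lemma~\ref{Lem:Steep} gives
\[
P_0(\Delta_\mu-\Delta)\le P_0(\Delta_\mu\one_{S_\mu})\le\frac{C\kappa^2}{\mu}\le\frac{C\kappa^3}{C_1\lambda}\le\frac{\epsilon^2}{16}
\]
for all $\psi\in\Psi(\epsilon)$. Since $\Pn\Delta\le\Pn\Delta_\mu$, we deduce that
\begin{equation}\label{Eq:Split}
(\Pn-P_0)\Delta\le\frac{\epsilon^2}{16}+(\Pn-P_0)\Delta_{2\lambda}+\sum_{\nu\in\D:\,2\lambda\le\nu<\mu}(P_0-\Pn)W_\nu.
\end{equation}
Define $Z_\epsilon$ by replacing each random term on the right by the supremum of its positive part over $\Psi(\epsilon)$, and adding the results.

For $\nu\ge2\lambda$, Lemma~\ref{Lem:Steep} gives $P_0(w^2\one_{\{W_\nu>0\}})\lesssim\kappa/\nu$ and $P_0W_\nu^2\le P_0\Delta_\nu^2\lesssim\epsilon^2$. So Lemma~\ref{Lem:Chain} applies with $B=C(\kappa\nu)^{1/2}$ and $\sigma=C\epsilon$. The resulting bounds grow geometrically in $\nu$, and $\kappa\mu\lesssim\lambda$. The contribution of the sum in~\eqref{Eq:Split} to $\E Z_\epsilon$ is therefore at most a constant multiple of
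\begin{equation}\label{Eq:Target}
\begin{cases}\epsilon^{1-d/4}\lambda^{d/4}n^{-1/2}=\epsilon^2(\epsilon_*/\epsilon)^{1+d/4}&\text{if } d\le3,\\
\lambda^{1/2}r_{n,d}^2=\epsilon^2(\epsilon_*/\epsilon)^2&\text{if } d\ge4.\end{cases}
\end{equation}
Both expressions are at most $\epsilon^2(\epsilon_*/\epsilon)^{5/4}$. We finish by showing that~\eqref{Eq:Target} also bounds the contribution of $\Delta_{2\lambda}$.

\medskip
\emph{The remaining part when $d\ge4$}: Write
\[
\Delta_{2\lambda}=h-h\wedge T_1\psi-\sum_{\nu\in\D:\,\nu\le\lambda}W_\nu.
\]
Since $0\le h\le\psi_0$ and $\psi_0^2e^{-\psi_0}\lesssim e^{-\|x\|/2}$, we have $\E|(\Pn-P_0)h|\lesssim n^{-1/2}$. Lemma~\ref{Lem:Chain} applies to the functions $h\wedge T_1\psi$ with $B=C$. On $S_\nu$ we have $f_0\le Ae^{-h}\le Ae^{-T_\nu\psi}$, so Lemma~\ref{Lem:T}(iv) gives $P_0(w^2\one_{S_\nu})\lesssim1/\nu$. Thus Lemma~\ref{Lem:Chain} applies to $W_\nu$ with $B=C\nu^{1/2}$. The total contribution is at most $C\lambda^{1/2}r_{n,d}^2$.

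\medskip
\emph{The remaining part when $d\le3$}: By Lemma~\ref{Lem:Entropy}, the class $\{\Delta_{2\lambda}:\psi\in\Psi(\epsilon)\}$ contains an $\epsilon$-net $\mathcal N$ for $\|\cdot\|_w$ with $H:=\log(|\mathcal N|+1)\lesssim(\lambda/\epsilon)^{d/2}$. For $\Delta'\in\mathcal N$ and $t\in[0,1]$, Lemma~\ref{Lem:Steep} yields
\[
\log P_0e^{t(\Delta'-P_0\Delta')}\le P_0(e^{t\Delta'}-1-t\Delta')\le t^2P_0(e^{\Delta'}-1-\Delta')\lesssim t^2\epsilon^2.
\]
Bounding a maximum of exponentials by their sum, and optimising over $t$, we obtain
\[
\E\max_{\Delta'\in\mathcal N}\{(\Pn-P_0)\Delta'\}_+\lesssim\epsilon\Bigl(\frac Hn\Bigr)^{1/2}+\frac Hn
\lesssim\epsilon^2\bigl\{(\epsilon_*/\epsilon)^{1+d/4}+(\epsilon_*/\epsilon)^{2+d/2}\bigr\}.
\]
Given $\psi\in\Psi(\epsilon)$, choose $\Delta'\in\mathcal N$ with $\|\Delta_{2\lambda}-\Delta'\|_w\le\epsilon$, and put $V:=\Delta'+\epsilon w-\Delta_{2\lambda}$. Then $0\le V\le2\epsilon w$, and
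\[
(\Pn-P_0)\Delta_{2\lambda}=(\Pn-P_0)\Delta'+\epsilon(\Pn-P_0)w+(P_0-\Pn)V.
\]
The middle term has expected absolute value at most $C\epsilon n^{-1/2}$. Lemma~\ref{Lem:Chain} applies to the class of functions $V$ with $K=C\lambda$, $m=P_0w^2\lesssim1$ and $\sigma=C\epsilon$. Since $\epsilon_*\le\epsilon\le1\le\lambda$, all three contributions are bounded by a constant multiple of~\eqref{Eq:Target}. This proves~\eqref{Eq:Claim}.
\end{proof}

\section{Proofs from Section~\ref{Sec:Lower}}\label{Sec:ProofsLower}

\begin{proof}[Proof of Theorem~\ref{Thm:Lower}]
For~(i), let $u_n$ interpolate $t^2/2$ linearly on all of $\delta_n\mathbb Z$, and apply Proposition~\ref{Prop:Local} with $t_n=0$ and $\ell_n=1$. Since $\delta_n^2\asymp n^{-1/d}$, this gives the bound for large $n$. Lemma~\ref{Lem:Minimax} covers the finitely many remaining values of $n$, after reducing $c_d$.

For~(ii), and for $j\ge4$, let $L_j$ be the largest integer power of $2$ not exceeding $j^{-2}$. Then $L_j\ge2^{-j}$. Place intervals $I_4,I_5,\ldots$ of lengths $8L_4,8L_5,\ldots$ side by side, starting at $0$. They lie in $[0,4]$. The endpoints and midpoint of $I_j$ are multiples of $L_j$, and hence of $2^{-j}$. On $I_j$, let $u$ be the linear interpolant of $t^2/2$ at the points of $2^{-j}\mathbb Z$, and elsewhere let $u(t):=t^2/2$. This function is convex, because it is obtained from a convex function by taking chords over non-overlapping intervals. Now apply Proposition~\ref{Prop:Local} with $u_n=u$, with $t_n$ the midpoint of $I_{j_n}$, and with $\ell_n=L_{j_n}\asymp\log^{-2}n$.
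\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Local}]
We drop the subscript $n$ from $\delta_n$ and $\ell_n$, and take $n$ large. In this proof, $\psi_0:=-\log f_0$ and $\hat\psi:=-\log\fn$. Thus $\psi_0(x)=c_0+\sum_iu_n(x_i)$, where $|c_0|\lesssim1$. Let $B_k:=[t_n-k\ell,t_n+k\ell]^d$, and note that $f_0\asymp1$ on $B_4$. The grid $\delta\mathbb Z^d$ divides $B_2$ into $(4\ell/\delta)^d$ cubes of side $\delta$, which we call \emph{cells}. The function $\psi_0$ is affine on each cell.

\medskip
\emph{The comparison function}: Let $v(t):=t^2/2$ on $[t_n-\ell,t_n+\ell]$, extended to $\R$ by its tangents at the two endpoints. Put
\[
\chi_0(x):=c_0+d\delta^2+\sum_{i=1}^dv(x_i).
\]
The interpolant exceeds $t^2/2$ by at most $\delta^2/8$, and $u_n(t)\ge t^2/2$ everywhere. Therefore
\begin{equation}\label{Eq:Chi}
\chi_0-\psi_0\ge\delta^2\ \text{ on } B_1,\qquad
(\chi_0-\psi_0)(x)\le d\delta^2-\tfrac12\operatorname{dist}(x,B_1)^2\ \text{ for all } x\in\R^d.
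\end{equation}

For a cell $Q$, let $Z_Q$ be the supremum of $|(\Pn-P_0)(g\one_Q)|$ over all convex $g:Q\to[-1,1]$. With probability tending to one, no observation lies on the boundary of a cell, and
\begin{equation}\label{Eq:Event}
\Pn(B_1)\le C\ell^d,\qquad
\bigl|(\Pn-P_0)\{(\chi_0-\psi_0)\one_{B_1}\}\bigr|\le n^{-1/2},\qquad
\max_QZ_Q\le C\delta^{d-2}n^{-2/d}.
\end{equation}
The first two bounds follow from Chebyshev's inequality, since $n\ell^d\to\infty$ and $|\chi_0-\psi_0|\le d\delta^2\to0$ on $B_1$. The third follows from Lemma~\ref{Lem:Cell} and a union bound over the $O(n^{1/2})$ cells. We work on this event from now on.

Divide $B_1$ into congruent cubes of side $s\asymp n^{-1/d}$, small enough that, by~\eqref{Eq:Event}, at least half of them have no observation in their interior. Fix a non-zero smooth function $\zeta:\R^d\to[0,1]$ with compact support in $(0,1)^d$ and with Hessian bounded below by $-I$. Let
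\[
\xi(x):=\sum_ys^2\zeta\bigl((x-y)/s\bigr),
\]
where the sum is over the lower corners $y$ of the empty cubes. Then $0\le\xi\le s^2\le\delta^2$, and
\begin{equation}\label{Eq:Bump}
\Pn\xi=0,\qquad P_0\xi\ge c_1\ell^dn^{-2/d},
\end{equation}
where $c_1>0$ depends only on $d$. The function $\xi$ is supported in the interior of $B_1$, where $\chi_0$ has Hessian $I$. Hence $\chi:=\chi_0+\xi$ is convex. We will apply~\eqref{Eq:M1} with $g=e^{-\chi}$, so that $\Delta=(\chi-\hat\psi)_+$.

Suppose, for a contradiction, that
\begin{equation}\label{Eq:Contra}
\tv(\fn,f_0)\le\gamma\ell^d\delta^2,
\end{equation}
where $\gamma\in(0,1]$ will be chosen at the end. No constant below depends on $\gamma$. Where $\fn<f_0$, we have $\Delta\le(\chi-\psi_0)_+\le(d+1)\delta^2$. Since $\delta^4\le n^{-2/d}$, inequality~\eqref{Eq:M1} gives
\begin{equation}\label{Eq:Below}
(\Pn-P_0)\Delta\ge-(d+1)\gamma\ell^dn^{-2/d}.
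\end{equation}

\medskip
\emph{Pointwise consequences of~\eqref{Eq:Contra}}: Let $G:=\{x\in B_4:1/2\le\fn(x)/f_0(x)\le2\}$. By~\eqref{Eq:Contra}, the set $B_4\setminus G$ has volume $O(\ell^d\delta^2)$. So $G$ meets every axis-parallel cube of side $\ell/4$ in $B_4$. Also $|\hat\psi|\lesssim1$ on $G$. Choose a point of $G$ in each of the $2^d$ such cubes at the corners of $B_4$. The convex hull of these points contains $B_{15/4}$, so $\hat\psi\le C$ on $B_{15/4}$. For $x\in B_3$, choose $y\in G$ in the cube of side $\ell/4$ centred at $x$. Then $\hat\psi(x)\ge2\hat\psi(y)-\hat\psi(2y-x)\ge-C$.

Thus $|\hat\psi|\lesssim1$ on $B_3$. The error $R:=\hat\psi-\psi_0$ therefore satisfies $|R|\lesssim|\fn-f_0|$ there, and
\begin{equation}\label{Eq:L1}
\int_{B_3}|R|\lesssim\gamma\ell^d\delta^2.
\end{equation}

We use Lemma~\ref{Lem:Interp} twice. First, rescaling $B_3$ to $[-3,3]^d$ gives $\sup_{B_2}|R|\lesssim\delta^{2/(d+1)}=o(\ell^2)$. It follows that
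\begin{equation}\label{Eq:Support}
\Delta=0\quad\text{outside } B_2.
\end{equation}
Indeed, let $x\notin B_2$, let $z$ be the nearest point of $B_1$ to $x$, and let $y$ be the point where the segment $[z,x]$ meets $\partial B_2$. On this segment, $\chi=\chi_0$ is affine, so $\hat\psi-\chi$ is convex. By~\eqref{Eq:Chi}, it is at most $o(\ell^2)$ at $z$, and at least $\ell^2/2-o(\ell^2)$ at $y$. It is therefore positive at $x$.

Second, for a cell $Q$, let $Q'\subseteq B_3$ be the concentric cube of side $3\delta/2$, and put
\[
a_Q:=\delta^{-2}\sup_Q|R|,\qquad b_Q:=\delta^{-d-2}\int_{Q'}|R|.
\]
On $Q'$, the function $\psi_0$ is within $C\delta^2$ of an affine function. Subtract that function from $\psi_0$ and $\hat\psi$, divide by $\delta^2$, and rescale $Q'$ to $[-3,3]^d$. Lemma~\ref{Lem:Interp} then gives $a_Q\lesssim b_Q+b_Q^{1/(d+1)}$. The cubes $Q'$ have bounded overlap, so by~\eqref{Eq:L1} the average of $b_Q$ over the cells is $O(\gamma)$. By Jensen's inequality,
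\begin{equation}\label{Eq:aQ}
\sum_Qa_Q\lesssim\gamma^{1/(d+1)}(\ell/\delta)^d.
\end{equation}

\medskip
\emph{The empirical process}: Put $J:=\chi-\psi_0$, so that $\Delta=\max(J,R)-R$ on $B_2$. Since $\psi_0$ is affine on each cell, the functions $J$, $R$ and $\max(J,R)$ are convex on each cell. There are three cases.
\begin{enumerate}
\item If $Q\subseteq B_1$ and $a_Q\le1$, then $R\le J$ on $Q$ by~\eqref{Eq:Chi}. So $\Delta-J=-R$ on $Q$.
\item If $Q\subseteq B_1$ and $a_Q>1$, then $\Delta-J=\max(J,R)-R-J$. Each of these three convex functions is bounded in absolute value on $Q$ by $(d+1)a_Q\delta^2$.
\item If $Q\not\subseteq B_1$, let $\iota_Q:=1$ when $Q$ is within distance $(2d)^{1/2}\delta$ of $B_1$, and $\iota_Q:=0$ otherwise. By~\eqref{Eq:Chi}, both $R$ and $\max(J,R)$ are bounded in absolute value on $Q$ by $(a_Q+d\iota_Q)\delta^2$.
\end{enumerate}
Set $\iota_Q:=0$ for $Q\subseteq B_1$. In all three cases,
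\[
\bigl|(\Pn-P_0)\{(\Delta-J\one_{B_1})\one_Q\}\bigr|\lesssim(a_Q+\iota_Q)\delta^2Z_Q.
\]
Moreover, $\sum_Q\iota_Q\lesssim(\ell/\delta)^{d-1}$. We sum over the cells, using~\eqref{Eq:Support}, and recall that $J=\chi_0-\psi_0+\xi$. By~\eqref{Eq:Event}, \eqref{Eq:Bump} and~\eqref{Eq:aQ},
\[
(\Pn-P_0)\Delta\le-c_1\ell^dn^{-2/d}+n^{-1/2}+C\ell^dn^{-2/d}\bigl(\gamma^{1/(d+1)}+\delta/\ell\bigr).
\]
Here $\delta/\ell\to0$, and $n^{-1/2}=o(\ell^dn^{-2/d})$ because $d\ge5$. Choose $\gamma$ so that $(d+1)\gamma+C\gamma^{1/(d+1)}\le c_1/2$. Then the last display contradicts~\eqref{Eq:Below} for all large $n$. So~\eqref{Eq:Contra} fails on an event whose probability tends to one.
\end{proof}

\section{Appendix}

We write $N(\eta,\G,\|\cdot\|)$ for the $\eta$-covering number of a class $\G$. We use the following theorem of \citet{Bronshtein1976}: the class $\mathcal C$ of convex, $1$-Lipschitz functions from $[-1,1]^d$ to $[-1,1]$ satisfies
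\begin{equation}\label{Eq:Bron}
\log N(\eta,\mathcal C,\|\cdot\|_\infty)\lesssim\eta^{-d/2}\qquad\text{for all }\eta>0.
\end{equation}

\subsection{Auxiliary results from Section~\ref{Sec:Upper}}

\subsubsection{Auxiliary results for Theorem~\ref{Thm:Upper}}

\begin{lemma}\label{Lem:Normal}
There exist $A,b\ge1$, depending only on $d$, with the following property. Every density in $\F_d$ has an invertible affine image $f_0=Ae^{-\psi_0}$ such that $\psi_0\in\Psi$ and, when sampling from $f_0$, we have $\Pr(\Omega^c)\lesssim1/n$.
\end{lemma}
\begin{proof}
We use three known facts.
\begin{enumerate}
\item If $f\in\F_d$ has mean zero and identity covariance matrix, then $f(x)\le Ce^{-c\|x\|}$ for all $x$ \citep{Fresen2013}, and $f(x)\ge c$ for $\|x\|\le1/9$ \citep[Theorem~5.14]{LV2007}.
\item The log-concave projection of a distribution $Q$ has the same mean $\mu_Q$ as $Q$ \citep[Remark~2.3]{DSS2011}.
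\item The covariance matrix $\Sigma$ of this projection satisfies $(v^\top\Sigma v)^{1/2}\asymp\int|v^\top(x-\mu_Q)|\,dQ(x)$ for all $v\in\R^d$ \citep[Corollary~8]{BS2021}.
\end{enumerate}
The projections of $P_0$ and $\Pn$ are $f_0$ and $\fn$ respectively.

First transform $f_0$ to have mean zero and identity covariance matrix. By the third fact, $\int|v^\top x|\,dP_0\asymp1$ for unit vectors $v$. Apply Chebyshev's inequality to the empirical means of $x$, of $\|x\|$, and of $|v^\top x|$ for $v$ in a sufficiently fine finite net of the unit sphere. Outside an event of probability $O(1/n)$, the sample mean $\bar X$ then has norm at most any prescribed small constant, and $\int|v^\top(x-\bar X)|\,d\Pn\asymp1$ for all unit vectors $v$. In that case $\fn$ has mean $\bar X$, and the eigenvalues of its covariance matrix are of order one. By the first fact, both $f_0$ and $\fn$ are then at most $Ce^{-c\|x\|}$ everywhere, and at least $c$ on a ball of radius $c$ about the origin. Rescaling $x$ by a constant gives~\eqref{Eq:Psi}.
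\end{proof}

\begin{lemma}\label{Lem:T}
Let $\psi\in\Psi$ and $\nu\ge1$, and recall that $w(x)=(1+\|x\|)^2$.
\begin{enumerate}
\item[(i)] The function $T_\nu\psi$ is finite, convex and $2b^2\nu$-Lipschitz. It is non-decreasing in $\nu$, and $\|x\|\le T_\nu\psi(x)\le\psi(x)$ for all $x$.
\item[(ii)] $T_\nu\psi(tx)+\nu\ge t\{T_\nu\psi(x)+\nu\}$ for all $x$ and all $t\in(0,1]$.
\item[(iii)] On each ray from the origin, either $T_\nu\psi=\psi$, or there is a point $z\ne0$ such that $T_\nu\psi=\psi$ on $[0,z]$ and
\[
T_\nu\psi(sz)=s\psi(z)+(s-1)\nu\qquad\text{for all } s\ge1.
\]
\item[(iv)] $\int_{\{T_\nu\psi<\psi\}}w^2e^{-T_\nu\psi}\lesssim1/\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $T_\nu\psi(x)=\inf_{s\ge1}\{s\psi(x/s)+(s-1)\nu\}$. The expression in braces is jointly convex in $(x,s)$, is non-decreasing in $\nu$, is at least $\|x\|$, and equals $\psi(x)$ when $s=1$. Taking $s=\max(1,b\|x\|)$ shows that $T_\nu\psi(x)\le(b+\nu)\max(1,b\|x\|)$. A convex function on $\R^d$ with this growth is $b(b+\nu)$-Lipschitz. This proves~(i). Part~(ii) is immediate from~\eqref{Eq:T}.

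For~(iii), fix a unit vector $\theta$ and let $F(\rho):=\{\psi(\rho\theta)+\nu\}/\rho$ for $\rho>0$. Then
\[
T_\nu\psi(\rho\theta)+\nu=\rho\inf_{0<\rho'\le\rho}F(\rho').
\]
Now $F$ is a lower semi-continuous convex function of $1/\rho$, is finite for small $\rho$, and tends to infinity as $\rho\to0$. So either $F$ is non-increasing on $(0,\infty)$, or it has a global minimiser $\rho_*$ and is non-increasing on $(0,\rho_*]$. These give the two alternatives, with $z=\rho_*\theta$.

For~(iv), we use polar coordinates. Only rays of the second kind contribute. Put $M:=\|z\|^de^{-\psi(z)}$. Since $w(sz)\le s^2w(z)$ and $T_\nu\psi(sz)\ge\psi(z)+(s-1)\nu$ for $s\ge1$, the radial integral is at most
\begin{equation}\label{Eq:Ray}
w(z)^2M\int_1^\infty s^{d+3}e^{-(s-1)\nu}\,ds\lesssim\frac{w(z)^2M}{\nu}.
\end{equation}
Finally, $w(z)^2M\lesssim1$ because $\psi(z)\ge\|z\|$.
\end{proof}

The next bound is known; see for example \citet{KDR2019}. We include the standard argument to make clear that no logarithmic factor is lost.
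\begin{lemma}\label{Lem:Minimax}
Every estimator $\tilde f_n$ satisfies $\sup_{f_0\in\F_d}\E_{f_0}\tv(\tilde f_n,f_0)\gtrsim n^{-2/(d+4)}$.
\end{lemma}
\begin{proof}
Let $s:=1/\lceil n^{1/(d+4)}\rceil$, and divide $[0,1]^d$ into cubes of side $s$ with lower corners $y_j$. Fix a non-zero smooth $\zeta$ with compact support in $(0,1)^d$ and $\int\zeta=0$. Let $\varphi$ be the standard Gaussian density. For signs $\omega_j\in\{-1,1\}$, put
\[
f_\omega(x):=\varphi(x)+\gamma s^2\sum_j\omega_j\zeta\bigl((x-y_j)/s\bigr).
\]
The perturbation and its first two derivatives are $O(\gamma)$, so $f_\omega\in\F_d$ for a small constant $\gamma>0$. Changing one sign alters $f_\omega$ on one cube only. The change is of order $\gamma s^{d+2}$ in $L_1$, and at most $C\gamma^2s^{d+4}\le C\gamma^2/n$ in squared Hellinger distance. For small $\gamma$, Assouad's lemma \citep[Section~2.7]{Tsybakov2009} gives a lower bound of order $s^{-d}\cdot s^{d+2}=s^2$.
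\end{proof}

\subsubsection{Auxiliary results for the proof of Proposition~\ref{Prop:Over}}

\begin{lemma}\label{Lem:Steep}
Let $h=T_\lambda\psi_0$, and use the notation~\eqref{Eq:Notation}. Suppose that $\psi\in\Psi$ and $\En(\psi)\le\epsilon^2$, and let $\kappa:=(\lambda\epsilon^2)^{1/3}\wedge1$. Then for every $\nu\ge2\lambda$,
\[
P_0(w^2\one_{S_\nu})\lesssim\frac\kappa\nu,\qquad
P_0(\Delta_\nu\one_{S_\nu})\lesssim\frac{\kappa^2}\nu,\qquad
P_0(e^{\Delta_\nu}-1-\Delta_\nu)\lesssim\epsilon^2.
\]
\end{lemma}
\begin{proof}
Let $w_0:=w^2$ and $w_1:=w_2:=1$. We first show that
\begin{equation}\label{Eq:Three}
\int_{S_\nu}w_p\,(\Delta_\nu\wedge1)^pe^{-T_\nu\psi}\lesssim\frac{\kappa^{p+1}}{\nu}\qquad\text{for } p=0,1,2.
\end{equation}
In polar coordinates, let $I_p(\theta)$ be the radial integral in direction $\theta$ for the left-hand side of~\eqref{Eq:Three}, and let $E(\theta)$ be the radial integral for $\En(\psi)$. Both include the Jacobian. Fix $\theta$. If $T_\nu\psi=\psi$ on the ray, then $I_p(\theta)=0$. Otherwise, take $z$ from Lemma~\ref{Lem:T}(iii), and put
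\[
a:=h(z)-\psi(z),\qquad\alpha:=a\wedge1,\qquad M:=\|z\|^de^{-\psi(z)}.
\]

Consider the part of the ray beyond $z$. Lemma~\ref{Lem:T}(ii), applied to $\psi_0$ and $\lambda$, gives $h(sz)\le sh(z)+(s-1)\lambda$ for $s\ge1$. Hence
\[
(h-T_\nu\psi)(sz)\le sa-(s-1)\nu/2\qquad\text{for } s\ge1.
\]
If $a\le0$, then $I_p(\theta)=0$, so assume that $a>0$. If $a\le1/2$, then since $\nu\ge2$, the right-hand side is at most $a-(s-1)\nu/4$. In that case $\Delta_\nu(sz)\le a$, and $sz\in S_\nu$ only if $1<s\le1+4a/\nu\le2$. If $a>1/2$, we bound $\Delta_\nu\wedge1$ by $1$ and integrate as in~\eqref{Eq:Ray}. In both cases,
\begin{equation}\label{Eq:Out}
I_p(\theta)\lesssim w_p(z)M\alpha^{p+1}/\nu.
\end{equation}

Now consider the part of the ray before $z$. For $t\in(0,1]$, Lemma~\ref{Lem:T}(ii) gives $h(tz)\ge th(z)-(1-t)\lambda$. Convexity gives $\psi(tz)\le t\psi(z)+(1-t)b\le\psi(z)+b$. Therefore
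\[
(h-\psi)(tz)\ge t\alpha-(1-t)(\lambda+b)\ge\alpha-3b\lambda(1-t),
\]
which is at least $\alpha/2$ when $1-t\le\alpha/(6b\lambda)$. Integrating over this range of $t$ yields
\begin{equation}\label{Eq:In}
E(\theta)\gtrsim M\alpha^3/\lambda.
\end{equation}

Since $M\le\|z\|^de^{-\|z\|}$, we have $M\alpha^3\lesssim1$ and $w_p(z)M^{(2-p)/3}\lesssim1$ for $p=0,1,2$. It follows from~\eqref{Eq:Out} and~\eqref{Eq:In} that
\[
\nu I_p(\theta)\lesssim(M\alpha^3)^{(p+1)/3}\lesssim\bigl[\{\lambda E(\theta)\}\wedge1\bigr]^{(p+1)/3}.
\]
Integrating over $\theta$ and applying Jensen's inequality proves~\eqref{Eq:Three}.

On $\{\Delta_\nu>0\}$, we have $f_0\le Ae^{-h}=Ae^{-\Delta_\nu}e^{-T_\nu\psi}$. For $x\ge0$,
\[
e^{-x}\le1,\qquad xe^{-x}\le x\wedge1,\qquad(e^x-1-x)e^{-x}\le(x\wedge1)^2.
\]
The first two assertions now follow from~\eqref{Eq:Three} with $p=0,1$. For the third, the set $S_\nu$ contributes at most $C\kappa^3/\nu\le C\epsilon^2$. On $\{\Delta_\nu>0\}\setminus S_\nu$ we have $T_\nu\psi=\psi$, so this set contributes at most $\En(\psi)\le\epsilon^2$.
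\end{proof}

\begin{lemma}\label{Lem:Entropy}
Let $\mathcal C_K$ be the class of convex, $K$-Lipschitz functions $g$ on $\R^d$ with $|g(0)|\le K$. Then $\|g\|_w\le K$ for all $g\in\mathcal C_K$, and $\log N(\eta,\mathcal C_K,\|\cdot\|_w)\lesssim(K/\eta)^{d/2}$ for all $\eta>0$.
\end{lemma}
\begin{proof}
The first claim holds because $|g(x)|\le K(1+\|x\|)$. Let $Q_j:=[-2^j,2^j]^d$ for $j\ge0$, and $Q_{-1}:=\emptyset$. On $Q_j\setminus Q_{j-1}$ we have $w\ge4^{j-1}$, so it suffices to approximate $g$ there with uniform error $4^{j-1}\eta$. After rescaling,~\eqref{Eq:Bron} gives a net for this with log-cardinality at most $C(2^{-j}K/\eta)^{d/2}$. For all large $j$, the zero function suffices. Take the product of these nets and sum over $j$.
\end{proof}

The following chaining bound uses only approximations from below. These never enlarge the support of a function, and their lower tails are controlled by second moments.
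\begin{lemma}\label{Lem:Chain}
Let $\G$ be a class of non-negative continuous functions on $\R^d$ such that $\|g\|_w\le K$ for all $g\in\G$, and $\log N(\eta,\G,\|\cdot\|_w)\le(K/\eta)^{d/2}$ for $0<\eta\le K$. Suppose that $P_0(w^2\one_{\{g>0\}})\le m$ and $P_0g^2\le\sigma^2$ for all $g\in\G$. Then, with $B:=Km^{1/2}$,
\[
\E\sup_{g\in\G}\{(P_0-\Pn)g\}_+\lesssim
\begin{cases}\sigma^{1-d/4}B^{d/4}n^{-1/2}&\text{if } d\le3,\\ B\,r_{n,d}^2&\text{if } d\ge4.\end{cases}
\]
\end{lemma}
\begin{proof}
The class is separable for $\|\cdot\|_w$, so the supremum is measurable. Let $\eta_j:=2^{-j}K$ and $g_0:=0$. For $j\ge1$, choose $\tilde g_j$ from a minimal $(\eta_j/4)$-net so that $\|g-\tilde g_j\|_w\le\eta_j/4$, and put $g_j:=(\tilde g_j-3\eta_jw/4)_+$. Then
\[
(g-\eta_jw)_+\le g_j\le(g-\eta_{j+1}w)_+\qquad\text{for all } j\ge0.
\]
Hence $0\le g_j-g_{j-1}\le g\wedge(\eta_{j-1}w)$. This increment has $L_2(P_0)$ norm at most $\sigma\wedge(2^{1-j}B)$. As $g$ varies, it ranges over a set of log-cardinality at most $C2^{jd/2}$.

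A random variable $Y\ge0$ satisfies $\E e^{t(\E Y-Y)}\le\exp(t^2\E Y^2/2)$ for $t\ge0$, because $e^{-y}\le1-y+y^2/2$ for $y\ge0$. The usual bound for the maximum of finitely many variables with sub-Gaussian upper tails therefore gives
\[
\E\sup_{g\in\G}\{(P_0-\Pn)(g_j-g_{j-1})\}_+\lesssim\{\sigma\wedge(2^{-j}B)\}\,2^{jd/4}n^{-1/2}.
\]
Also, $(P_0-\Pn)(g-g_k)\le P_0(g-g_k)\le\eta_kP_0(w\one_{\{g>0\}})\le2^{-k}B$. For every $k\ge1$, the expectation in the lemma is thus at most
\[
2^{-k}B+Cn^{-1/2}\sum_{j=1}^k\{\sigma\wedge(2^{-j}B)\}\,2^{jd/4}.
\]
If $d\le3$, let $k\to\infty$ and split the sum where $2^j$ passes $B/\sigma$. If $d\ge4$, bound the minimum by $2^{-j}B$ and choose $2^k\asymp n^{2/d}$.
\end{proof}

\subsection{Auxiliary results from Section~\ref{Sec:Lower}}

\begin{lemma}\label{Lem:Cell}
In the setting of Proposition~\ref{Prop:Local}, each cell $Q$ satisfies $\Pr(Z_Q>C\delta^{d-2}n^{-2/d})\le1/n$.
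\end{lemma}
\begin{proof}
We may replace $Q$ by its interior, on which the class of functions is pointwise separable. We use a dyadic decomposition, as in \citet{GS2013}. Divide each side of $Q$ into intervals of lengths $2^{-k}\delta$, two for each $k\ge2$, so that the length of each interval equals its distance from the nearer endpoint. The products of these intervals partition $Q$ into boxes $\Lambda$.

Let $g:Q\to[-1,1]$ be convex. After a box $\Lambda$ has been mapped affinely onto $[-1,1]^d$, the restriction of $g$ to it is $C$-Lipschitz, so~\eqref{Eq:Bron} applies. Condition on the data, and suppose that $N\ge1$ observations fall in $\Lambda$. For independent random signs $\varepsilon_i$, Dudley's entropy bound gives
\[
\E_\varepsilon\sup_g\Bigl|\sum_{i:X_i\in\Lambda}\varepsilon_ig(X_i)\Bigr|
\lesssim\inf_{0<\eta\le1}\Bigl\{N\eta+N^{1/2}\int_\eta^2t^{-d/4}\,dt\Bigr\}\lesssim N^{1-2/d},
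\]
where we took $\eta=N^{-2/d}$ and used $d\ge5$. By symmetrisation and Jensen's inequality,
\[
\E Z_Q\lesssim\frac1n\sum_\Lambda\{nP_0(\Lambda)\}^{1-2/d}
\lesssim n^{-2/d}\delta^{d-2}\Bigl(\sum_{k\ge2}2^{-k(1-2/d)}\Bigr)^d\lesssim\delta^{d-2}n^{-2/d}.
\]
The functions $g\one_Q$ are bounded by $1$ and have variance $O(\delta^d)$. Talagrand's inequality \citep{Bousquet2002} shows that, with probability at least $1-1/n$,
\[
Z_Q\lesssim\E Z_Q+\Bigl(\frac{\delta^d\log n}{n}\Bigr)^{1/2}+\frac{\log n}{n}.
\]
Since $\delta^d\asymp n^{-1/2}$, the last two terms are $O(n^{-3/4}\log^{1/2}n)$. For $d\ge5$, this is of smaller order than $\delta^{d-2}n^{-2/d}\asymp n^{-1/2-1/d}$.
\end{proof}

\begin{lemma}\label{Lem:Interp}
Let $\phi,\phi_0:[-3,3]^d\to\R$ be convex, with $|\phi_0|\lesssim1$, and let $\beta:=\int_{[-3,3]^d}|\phi-\phi_0|$. Then
\[
\sup_{[-2,2]^d}|\phi-\phi_0|\lesssim\beta+\beta^{1/(d+1)}.
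\]
\end{lemma}
\begin{proof}
For a convex function on $[-3,3]^d$, the supremum norm and the Lipschitz constant on $[-2,2]^d$ are at most a constant multiple of the $L_1$ norm on $[-3,3]^d$ \citep[Section~6.3]{EG1992}. So on $[-2,2]^d$, the function $\phi-\phi_0$ is bounded by $L$ and is $L$-Lipschitz, where $L:=C(1+\beta)$. Let $a$ be the supremum in the statement. Then $|\phi-\phi_0|\ge a/2$ on a set of volume at least $c(a/L)^d$. Hence $a^{d+1}\lesssim\beta(1+\beta)^d$, which gives the result.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Barber and Samworth(2021)]{BS2021}
Barber, R. F. and Samworth, R. J. (2021). Local continuity of log-concave projection, with applications to estimation under model misspecification. \emph{Bernoulli}, \textbf{27}, 2437--2472.

\bibitem[Birg\'e and Massart(1993)]{BM1993}
Birg\'e, L. and Massart, P. (1993). Rates of convergence for minimum contrast estimators. \emph{Probab. Theory Related Fields}, \textbf{97}, 113--150.

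\bibitem[Bousquet(2002)]{Bousquet2002}
Bousquet, O. (2002). A Bennett concentration inequality and its application to suprema of empirical processes. \emph{C. R. Math. Acad. Sci. Paris}, \textbf{334}, 495--500.

\bibitem[Bronshtein(1976)]{Bronshtein1976}
Bronshtein, E. M. (1976). $\varepsilon$-entropy of convex sets and functions. \emph{Siberian Math. J.}, \textbf{17}, 393--398.

\bibitem[Carpenter et al.(2018)]{CDSS2018}
Carpenter, T., Diakonikolas, I., Sidiropoulos, A. and Stewart, A. (2018). Near-optimal sample complexity bounds for maximum likelihood estimation of multivariate log-concave densities. In \emph{Proceedings of the 31st Conference on Learning Theory}.

\bibitem[Cule et al.(2010)]{CSS2010}
Cule, M., Samworth, R. and Stewart, M. (2010). Maximum likelihood estimation of a multi-dimensional log-concave density. \emph{J. Roy. Statist. Soc. Ser. B}, \textbf{72}, 545--607.

\bibitem[Diakonikolas et al.(2017)]{DKS2017}
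Diakonikolas, I., Kane, D. M. and Stewart, A. (2017). Learning multivariate log-concave distributions. In \emph{Proceedings of the 30th Conference on Learning Theory}.

\bibitem[Doss and Wellner(2016)]{DW2016}
Doss, C. R. and Wellner, J. A. (2016). Global rates of convergence of the MLEs of log-concave and $s$-concave densities. \emph{Ann. Statist.}, \textbf{44}, 954--981.

\bibitem[D\"umbgen and Rufibach(2009)]{DR2009}
D\"umbgen, L. and Rufibach, K. (2009). Maximum likelihood estimation of a log-concave density and its distribution function: basic properties and uniform consistency. \emph{Bernoulli}, \textbf{15}, 40--68.

\bibitem[D\"umbgen et al.(2011)]{DSS2011}
D\"umbgen, L., Samworth, R. and Schuhmacher, D. (2011). Approximation by log-concave distributions, with applications to regression. \emph{Ann. Statist.}, \textbf{39}, 702--730.

\bibitem[Evans and Gariepy(1992)]{EG1992}
Evans, L. C. and Gariepy, R. F. (1992). \emph{Measure Theory and Fine Properties of Functions}. CRC Press.

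\bibitem[Feng et al.(2021)]{FGKS2021}
Feng, O. Y., Guntuboyina, A., Kim, A. K. H. and Samworth, R. J. (2021). Adaptation in multivariate log-concave density estimation. \emph{Ann. Statist.}, \textbf{49}, 129--153.

\bibitem[Fresen(2013)]{Fresen2013}
Fresen, D. (2013). A multivariate Gnedenko law of large numbers. \emph{Ann. Probab.}, \textbf{41}, 3051--3080.

\bibitem[Grenander(1956)]{Grenander1956}
Grenander, U. (1956). On the theory of mortality measurement. II. \emph{Skand. Aktuarietidskr.}, \textbf{39}, 125--153.

\bibitem[Guntuboyina and Sen(2013)]{GS2013}
Guntuboyina, A. and Sen, B. (2013). Covering numbers for convex functions. \emph{IEEE Trans. Inform. Theory}, \textbf{59}, 1957--1965.

\bibitem[Han(2021)]{Han2021}
Han, Q. (2021). Set structured global empirical risk minimizers are rate optimal in general dimensions. \emph{Ann. Statist.}, \textbf{49}, 2642--2671.

\bibitem[Kim et al.(2018)]{KGS2018}
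Kim, A. K. H., Guntuboyina, A. and Samworth, R. J. (2018). Adaptation in log-concave density estimation. \emph{Ann. Statist.}, \textbf{46}, 2279--2306. arXiv:1609.00861.

\bibitem[Kim and Samworth(2016)]{KS2016}
Kim, A. K. H. and Samworth, R. J. (2016). Global rates of convergence in log-concave density estimation. \emph{Ann. Statist.}, \textbf{44}, 2756--2779.

\bibitem[Kur et al.(2019)]{KDR2019}
Kur, G., Dagan, Y. and Rakhlin, A. (2019). Optimality of maximum likelihood for log-concave density estimation and bounded convex regression. arXiv:1903.05315.

\bibitem[Kur et al.(2024)]{KGGS2024}
Kur, G., Gao, F., Guntuboyina, A. and Sen, B. (2024). Convex regression in multidimensions: suboptimality of least squares estimators. \emph{Ann. Statist.}, \textbf{52}. arXiv:2006.02044.

\bibitem[Lov\'asz and Vempala(2007)]{LV2007}
Lov\'asz, L. and Vempala, S. (2007). The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms}, \textbf{30}, 307--358.

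\bibitem[Marshall(1970)]{Marshall1970}
Marshall, A. W. (1970). Discussion of Barlow and van Zwet's paper. In \emph{Nonparametric Techniques in Statistical Inference} (M. L. Puri, ed.). Cambridge University Press.

\bibitem[Samworth(2025)]{Samworth2025}
Samworth, R. J. (2025). Nonparametric inference under shape constraints: past, present and future. arXiv:2509.26040.

\bibitem[Seregin and Wellner(2010)]{SW2010}
Seregin, A. and Wellner, J. A. (2010). Nonparametric estimation of multivariate convex-transformed densities. \emph{Ann. Statist.}, \textbf{38}, 3751--3781.

\bibitem[Tsybakov(2009)]{Tsybakov2009}
Tsybakov, A. B. (2009). \emph{Introduction to Nonparametric Estimation}. Springer.

\end{thebibliography}

\end{document}
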